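\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\R{\mathbb{R}}
\def\N{\mathcal{N}}
\def\pa{\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Integral Geometry of Solitary Gravity Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} We integrate the momentum flux of a steady three-dimensional gravity wave of finite depth over vertical planes. We deduce that no fully localized solitary wave without trapped particles travels along a parallel current, whatever its shear and its stable stratification. For a large class of currents, including the classical irrotational case at every non-critical speed, it is enough that the wave decay like $o(r^{-1/2})$. This rate allows infinite energy and is optimal for the linearized problem.

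\section{Introduction}

We study steady three-dimensional gravity waves which decay in every horizontal direction. Vorticity, continuous stratification and interfaces are all allowed.

Let us describe the system. Fix $g>0$ and levels $-h=z_0<z_1<\dots<z_n=0$. A {\em current} is a pair of functions $U,\rho_0$ which are positive and $C^2$ on each closed interval $[z_{j-1},z_j]$ and may jump at the points $z_j$, with $\rho_0$ non-increasing on $[-h,0]$. It represents, in the frame of the wave, the parallel flow with velocity $U(z)e_1$, density $\rho_0(z)$ and pressure $p_0(z)=g\int_z^0\rho_0$.

A {\em wave} consists of $C^1$ functions $-h=\eta_0<\eta_1<\dots<\eta_n$ of $(x,y)\in\R^2$, and of a velocity $u$, a pressure $p$ and a density $\rho>0$ which are $C^1$ in each closed layer $\Omega_j=\{\eta_{j-1}\le z\le\eta_j\}$ and satisfy there
\begin{equation}\label{E}
\dv(\rho\,u\otimes u)+\nabla p+g\rho e_3=0,\qquad \dv u=0,\qquad u\cdot\nabla\rho=0 .
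\end{equation}
The velocity is tangent to $\pa\Omega_j$, the pressure is continuous in $\Omega=\bigcup\Omega_j$, and $p=0$ on the free surface $z=\eta_n$.

To compare a wave with a current, let $\bar z$ be the function on $\Omega_j$ which is affine in $z$ and equals $z_{j-1}$ and $z_j$ on the lower and upper boundaries. Put $r=\sqrt{x^2+y^2}$. We say that the wave {\em decays with exponent} $\gamma>0$ if the differences
\begin{equation}\label{D}
\eta_j-z_j,\qquad u-U(\bar z)e_1,\qquad p-p_0(\bar z),\qquad \rho-\rho_0(\bar z)
\end{equation}
and their first derivatives are $O(r^{-\gamma})$. It is {\em trivial} if they vanish. Finally, the wave has {\em no trapped particles} if
\begin{equation}\label{T}
x(t)\to\pm\infty\ \hbox{ as }\ t\to\pm\infty\quad\hbox{on every particle path.}
\end{equation}
For a decaying wave this is weaker than the usual no-stagnation condition $u_1>0$. The existence problem for fully localized solitary gravity waves reads as follows.

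\begin{problem}\label{pb}
Does some current carry a nontrivial decaying wave satisfying \eqref{T}?
\end{problem}

Note that solitary waves independent of $y$ do exist on sheared and stratified currents, see [H] and [CWW], and that fully localized ones exist if surface tension is added, see [GS]. For irrotational flow of constant density, Craig [C] excluded fully localized gravity waves of one sign. Very recently Lokharu and Nilsson [LN] removed the sign condition, in finite and infinite depth, for profiles in $H^1\cap W^{1,\infty}$; on the scale of powers this corresponds to $\gamma>1$. Both results rest on the velocity potential. The only results for rotational waves known to us, such as [W] and [CFWW], require the vorticity vector to be constant in each layer.

We show that the answer to Problem \ref{pb} is negative, with no assumption on the size, sign or symmetry of the wave.

\begin{theorem}\label{th1}
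On any current, a wave which satisfies \eqref{T} and decays with an exponent $\gamma>1$ is trivial. The same holds, for any $g\ge0$, if the free surface is replaced by a rigid lid $\eta_n=0$.
\end{theorem}

The last statement contains a Liouville theorem for the Euler equations in a slab, which may be compared with the theorem of [HN] on flows in a plane strip.

For most currents much slower decay is enough. Call a current {\em regular} if on each interval $[z_{j-1},z_j]$ the vector $(\rho_0',U')$ either has no zero or vanishes identically. Examples are any shear with $\rho_0'<0$, any shear with $U'\ne0$, and any stack of uniform layers. Call a current {\em critical} if it carries a steady linear wave of infinite length. This means that there is a continuous $\zeta\not\equiv0$, of class $C^2$ on each interval, such that
\begin{equation}\label{crit}
(\rho_0U^2\zeta')'=g\rho_0'\zeta\ \hbox{ on each interval},\qquad \zeta(-h)=0,
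\end{equation}
and $\rho_0(U^2\zeta'-g\zeta)$ is continuous and vanishes at $0$. For constant density the condition is $g\int_{-h}^0U^{-2}dz=1$. Let $E(R)$ be the sum of the squared $L^2$ norms of the differences \eqref{D} over $\{r<R\}$.

\begin{theorem}\label{th2}
On a regular non-critical current, let a wave satisfy \eqref{T} and decay with an exponent $\gamma>1/4$. If $E(R)=o(R)$, and in particular if the differences \eqref{D} are $o(r^{-1/2})$, then the wave is trivial.
\end{theorem}

This is new already in the classical case, where \eqref{T} is not needed.

\begin{corollary}\label{cor}
Let $n=1$, let $\rho$ and $U$ be constant with $U^2\ne gh$, and let $\curl u=0$. If $\eta_1$, $\nabla\eta_1$, $u-Ue_1$ and $\nabla u$ are $o(r^{-1/2})$, then $\eta_1=0$ and $u=Ue_1$.
\end{corollary}

Linear waves decaying like $r^{-1/2}$ exist at every speed; see Section 7. Note, however, that our results do not contain those of [LN], which need no pointwise rate and include infinite depth.

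The method comes from the work of Nadirashvili and Vl\u adu\c t [NV] on compactly supported Euler flows. They observe that the flux of momentum through a plane does not change when the plane is moved, and therefore vanishes; they also turn a vanishing ray transform into a potential. We use vertical planes, for which gravity and the free surface make no contribution, and we take the particle paths as rays. The resulting potential replaces the velocity potential. For irrotational flow the integral of our identity \eqref{main} is an anisotropic Pohozaev identity, of the kind used in [BS] for the KP-II equation and in [LN]. The use of the momentum flux for a weighted energy estimate goes back, for water waves, to [AIT], and the threshold $o(R)$ is that of Rellich's theorem in the form given in [AH].

Section 2 collects some classical tools. In Section 3 we construct a vector field $w$ and its potential along the paths. Section 4 treats the plane integrals and proves Theorem \ref{th1}. In Section 5 we write the equations as a perturbed linear system, and in Section 6 we prove Theorem \ref{th2} and Corollary \ref{cor}. Section 7 discusses the hypotheses.

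\section{Stream Surfaces and Multipliers}

We write $\jb t=(1+|t|^2)^{1/2}$ and $u_\parallel=(u_1,u_2)$. A dot denotes the derivative along particle paths. We fix $\alpha\in C_0^\infty(-2,2)$ with $\alpha=1$ on $[-1,1]$. All waves below decay with some positive exponent, so that $u$ and $\nabla u$ are bounded.

The flow of $u$ preserves $\Omega_j$ and the measure $\rho\,dx\,dy\,dz$. Hence, if $f$ and $\dot f$ are continuous in each layer, then
\begin{equation}\label{tr}
\dv\int_{-h}^{\eta_n}\rho f\,u_\parallel\,dz=\int_{-h}^{\eta_n}\rho\dot f\,dz
\end{equation}
in the sense of distributions on $\R^2$. The Bernoulli function
$$B=\tfrac12\rho|u|^2+p+g\rho z$$
is constant on paths. For the current it equals $B_0(z)=\frac12\rho_0U^2+p_0+g\rho_0z$. We need the following form of Kelvin's circulation theorem.

\begin{lemma}\label{kel}
Let $X(t,\lambda)$ be the particle paths issuing from a $C^1$ curve $X(0,\lambda)$ in $\Omega_j$ on which $\rho$ and $B$ are constant. Then the form $u\cdot dX$ is exact in the variables $(t,\lambda)$.
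\end{lemma}

{\em Proof.} By \eqref{E}, and since $\rho$ and $B$ are constant on the family,
$$\pa_t(u\cdot X_\lambda)=\pa_\lambda\Big(\frac{|u|^2}2-\frac p\rho-gz\Big)=\pa_\lambda\Big(|u|^2-\frac B\rho\Big)=\pa_\lambda(u\cdot X_t).\qquad\square$$

The next result belongs to the Calder\'on--Zygmund theory for operator-valued kernels; see [RRT].\medskip

{\bf Multiplier theorem.} {\em Let $H$ be a Hilbert space, and let $b$ be a smooth function on $\R^2\setminus\{0\}$ whose values are bounded operators on $H$, with $\|\nabla^lb(\xi)\|\le C_l|\xi|^{-l}$ for all $l\ge0$. Then $b(D)$ is bounded on $L^t(\R^2;H)$ for $1<t<\infty$. It is also bounded on $L^2(\R^2;H)$ with any Muckenhoupt $A_2$ weight, in particular with the weight $\jb x^q$ for $|q|<1$.}

\begin{lemma}\label{log}
If $f\colon\R^2\to H$ is Lipschitz and $\nabla f\in L^2$, then $|f|\le C\log(2+r)$.
\end{lemma}

{\em Proof.} By Poincar\'e's inequality, the means of $f$ over two intersecting discs of comparable radii differ by at most $C\|\nabla f\|_{L^2}$. The unit discs about $0$ and $(x,y)$ are joined by a chain of $O(\log(2+r))$ such discs. \hfill$\square$

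\section{Vector Field $w$}

We subtract from the velocity of each particle the velocity which the same particle had far upstream.

\begin{definition}
A {\em labelling} of a wave is a pair of functions $s,\phi$, continuous in each layer, with $s(\Omega_j)\subset[z_{j-1},z_j]$, such that $U(s)$ is constant on paths and
\begin{equation}\label{lab}
\rho=\rho_0(s),\qquad B=B_0(s),\qquad \dot\phi=u\cdot w,\qquad\hbox{where }\ w=u-U(s)e_1 .
\end{equation}
\end{definition}

\begin{proposition}\label{p1}
Under the hypotheses of Theorem \ref{th1} there is a labelling with $|w|\le C\jb r^{-\gamma}$ and $|\phi|\le C\jb x^{1-\gamma}$.
\end{proposition}

{\em Proof.} We work in one layer. Choose $r_0,c>0$ such that $u_1\ge c$ for $r\ge r_0$. By \eqref{T}, each path crosses each plane $x=x_0$ with $|x_0|\ge r_0$ exactly once. By compactness there is $t_0$ such that a particle lying in $\{r\le r_0\}$ at time $0$ satisfies $\pm x\ge r_0$ for $\pm t\ge t_0$. Thus every path satisfies $|x(t)|\ge c(|t|-t_0)$ after a shift of time, and
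\begin{equation}\label{time}
\int_{-\infty}^\infty\jb{r(t)}^{-\gamma}dt\le C
\end{equation}
with $C$ independent of the path. In particular $y$ varies by a uniformly bounded amount on each path.

For $|x|\ge r_0$ the paths solve $d(y,z)/dx=(u_2,u_3)/u_1$. The right-hand side and its first derivatives are $O(|x|^{-\gamma})$, which is integrable. Consider the maps carrying the section $x=-r_0$ of the layer to the sections further upstream. By Gronwall's inequality they are uniformly bi-Lipschitz, and as $x\to-\infty$ they converge in $C^1$ to a diffeomorphism $(\lambda,s)$ onto $\R\times[z_{j-1},z_j]$. Likewise, the maps carrying the section $x=r_0$ downstream are uniformly Lipschitz.

Extend $\lambda$ and $s$ to be constant on paths. They are the upstream limits of $y$ and $z$, so that $\rho=\rho_0(s)$ and $B=B_0(s)$. The latter equation can be written as
$$\frac\rho2\big(U(s)^2-|u|^2\big)=p-p_0(\bar z)+g\rho\,(z-\bar z)+g\int_s^{\bar z}\big(\rho_0(s)-\rho_0(t)\big)\,dt .$$
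Since $\rho_0$ is monotone, the integral is at most $h|\rho-\rho_0(\bar z)|$ in absolute value. Therefore $U(s)-|u|=O(r^{-\gamma})$, which gives the bound for $w$.

We claim that the ray transform of $w$ along the paths vanishes:
\begin{equation}\label{ray}
\mathcal I(\lambda,s):=\int_{-\infty}^\infty u\cdot w\,dt=0 .
\end{equation}
Fix $s$. By Lemma \ref{kel} the form $w\cdot dX=u\cdot dX-U(s)\,dx$ is exact on the family of paths with this label. Integrate it over the contour formed by the paths $\lambda=\lambda_1$, $\lambda=\lambda_2$ and by the two arcs which join them within the family in the planes $x=\pm R$. As $R\to\infty$ the lengths of the arcs stay bounded and $w\to0$ on them. Hence $\mathcal I(\lambda_1,s)=\mathcal I(\lambda_2,s)$. For large $\lambda$ the whole path lies in $y\ge\lambda-C$, so $\mathcal I=O(\lambda^{1-\gamma})$. This proves \eqref{ray}.

Define $\phi$ at a point as the integral of $u\cdot w$ over the past of that point. It is continuous by dominated convergence, bounded by \eqref{time}, and $O(|x|^{1-\gamma})$ for $x\le-r_0$. By \eqref{ray} it is also minus the integral over the future, which gives the same bound for $x\ge r_0$. \hfill$\square$\medskip

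If $\gamma\le1$, the integrals along paths may diverge. For a regular current we read the label from $\rho$ and $B$ instead. A layer is called {\em uniform} if $\rho_0$ and $U$ are constant on the corresponding interval.

\begin{proposition}\label{p2}
Let the current be regular, and let the wave satisfy \eqref{T} and decay with exponent $\gamma>0$. Then there are a labelling and $C^1$ diffeomorphisms $F\colon\R^2\times[z_{j-1},z_j]\to\Omega_j$, under which $s$ becomes the third coordinate, such that:

$(i)$ for large $r$ we have $F(x,y,s)=(x,y,s+\zeta(x,y,s))$, where $\zeta$ and its first derivatives are $O(r^{-\gamma})$ and $\zeta(x,y,z_j)=\eta_j-z_j$;

$(ii)$ in a non-uniform layer $s$ is constant on paths;

$(iii)$ $\pa_x(\phi\circ F)=w\cdot F_x$ and $\pa_y(\phi\circ F)=w\cdot F_y$.
\end{proposition}

{\em Proof.} In a uniform layer $B_0$ is constant. The functions $\rho$ and $B$ are constant on paths and tend to $\rho_0$ and $B_0$, so they equal these constants. Then \eqref{E} gives $u\times\curl u=0$. Since $u\ne0$ by \eqref{T}, we have $\curl u=fu$ with $f$ continuous. As $\dv(fu)=0$, the function $f$ is constant on paths. It tends to zero at infinity, so $\curl u=0$. We take $s=\bar z$, let $F$ be the inverse of $(x,y,\bar z)$, and let $\phi$ be a potential of $w$.

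In a non-uniform layer consider the $C^2$ arc $\Gamma=(\rho_0,B_0)$. We have
$$B_0'=\rho_0UU'+\rho_0'\,(U^2/2+gz),$$
so $\Gamma'\ne0$. The arc is also injective: if $\rho_0$ takes the same value at two points, then it is constant between them, and there $B_0'\ne0$. Thus $S\circ\Gamma={\rm id}$ for some $S\in C^2(\R^2)$. On a path $(\rho,B)$ is constant and $(\rho,B)-\Gamma(\bar z)\to0$, so $(\rho,B)$ lies on the arc. Put $s=S(\rho,B)$. Then $(ii)$ and the first two equations in \eqref{lab} hold, and
\begin{equation}\label{sz}
s-\bar z=S(\rho,B)-S(\Gamma(\bar z))
\end{equation}
is $O(r^{-\gamma})$ together with its gradient. Since $s$ is invariant under the flow and every path goes to infinity, $\nabla s$ has no zero, and $s$ equals $z_{j-1}$ and $z_j$ on the two boundaries.

Choose a smooth vector field which equals $e_3$ for large $r$ and has a positive scalar product with $\nabla s$. Let $F(x,y,\cdot)$ be its integral curve from $(x,y,\eta_{j-1})$, parametrized by $s$. This is a diffeomorphism satisfying $(i)$. By Lemma \ref{kel} the form $w\cdot F_x\,dx+w\cdot F_y\,dy$ is locally exact, hence exact on $\R^2$, for each $s$. Let $\phi\circ F$ be its primitive vanishing at $x=y=0$. Then $(iii)$ holds, and $\dot\phi=u\cdot w$ because the paths lie in the level sets of $s$. \hfill$\square$

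\section{Plane Integrals of the Momentum Flux}

Given a labelling, define continuous functions of $(x,y)$ by
$$T_{il}=\int_{-h}^{\eta_n}(\rho\,w_iu_l+p\,\delta_{il})\,dz-\delta_{il}\int_{-h}^0p_0\,dz,\qquad i,l=1,2,$$
$$Y=\int_{-h}^{\eta_n}\rho\phi\,u_\parallel\,dz,\qquad \Theta=\int_{-h}^{\eta_n}\rho\,(2u_2^2+u_3^2)\,dz .$$

\begin{lemma}
In the sense of distributions,
\begin{equation}\label{divT}
\pa_xT_{i1}+\pa_yT_{i2}=0,\qquad i=1,2,
\end{equation}
\begin{equation}\label{main}
\Theta=T_{22}-T_{11}+\dv Y .
\end{equation}
\end{lemma}

{\em Proof.} Integrate the horizontal components of the first equation in \eqref{E} against a test function of $(x,y)$. The boundary terms containing $u$ vanish by tangency. Those containing $p$ cancel on the interfaces and vanish on the free surface. They also vanish on the bottom and on a rigid lid, where the normal is vertical. For $i=1$ we subtract \eqref{tr} with $f=U(s)$. This gives \eqref{divT}. Next, $T_{22}-T_{11}=\int\rho(u_2^2-w_1u_1)\,dz$, while \eqref{tr} with $f=\phi$ gives $\dv Y=\int\rho(w_1u_1+u_2^2+u_3^2)\,dz$. \hfill$\square$

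\begin{lemma}\label{end}
If \eqref{T} holds and $\Theta=0$, then the wave is trivial.
\end{lemma}

{\em Proof.} The paths are entire lines parallel to the $x$-axis. Hence $\eta_j$, $\rho$ and $B$ do not depend on $x$. Neither does $u_1$, since $\dv u=0$, and so neither does $p$. It remains to let $x\to\infty$ in \eqref{D}. \hfill$\square$\medskip

The first part of the next statement is the analogue of Lemma 3.1 and Proposition 5.1 in [NV].

\begin{proposition}\label{plane}
Let $\gamma>1$, and take the labelling of Proposition \ref{p1}. Then $\int_\R T_{22}(x,y)\,dx=0$ for every $y$. Moreover, the plane integral
$$\Phi(y)=\int_\R\int_{-h}^{\eta_n}\rho u_2\,(\phi-xw_1)\,dz\,dx=\int_\R(Y_2-xT_{12})\,dx$$
satisfies $\Phi'(y)=\int_\R\Theta(x,y)\,dx$.
\end{proposition}

{\em Proof.} The functions $T_{il}$, $Y_2$ and $\dv Y$ are $O(r^{-\gamma})$, and $xT_{12}=O(r^{1-2\gamma})$. So they are all integrable in $x$. Let $\beta\in C_0^\infty(\R)$. Test \eqref{divT} for $i=2$ with $\alpha(x/R)\beta(y)$ and let $R\to\infty$. We find that $\int T_{22}\,dx$ does not depend on $y$. It is $O(|y|^{1-\gamma})$, hence zero.

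Now test \eqref{divT} for $i=1$ with $x\alpha(x/R)\beta(y)$, and test $\dv Y$ with $\alpha(x/R)\beta(y)$. By Proposition \ref{p1}, $Y_1\to0$ uniformly as $x\to\pm\infty$. In the limit we get
$$\int\beta\,T_{11}=-\int\beta'\,xT_{12},\qquad\int\beta\dv Y=-\int\beta'\,Y_2 .$$
Thus \eqref{main} gives $\int_{\R^2}\beta\Theta=-\int_\R\beta'\Phi$. \hfill$\square$\medskip

{\em Proof of Theorem \ref{th1}.} The function $\Phi$ is non-decreasing. By the bounds just used it is $O(|y|^{1-\gamma})$ as $y\to\pm\infty$. Hence $\Phi=0$ and $\Theta=0$, and Lemma \ref{end} applies. \hfill$\square$

\section{Operators $A$ and $M$}

In this section and the next we assume the hypotheses of Theorem \ref{th2}. We use Proposition \ref{p2} and regard $u$, $w$, $\phi$ as functions of $(x,y,s)$.

Let $\nu$ be the finite positive measure on $(-h,0]$ such that $\nu((s,0])=g\rho_0(s)$ for $s\ne z_j$. It is carried by the points $z_j$ and by the non-uniform layers, inside which its density is $-g\rho_0'$. For a Lipschitz function $\zeta$ with $\zeta(-h)=0$, Fubini's theorem gives
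\begin{equation}\label{nu}
\int\zeta^2d\nu=2g\int_{-h}^0\rho_0\zeta\zeta'\,ds,\qquad
\int_{(s,0]}\zeta\,d\nu=g\rho_0(s)\zeta(s)+g\int_s^0\rho_0\zeta'\,dt .
\end{equation}
Consider the complex Hilbert spaces $H=L^2((-h,0),\rho_0\,ds)$ and $H_\nu=L^2(\nu)$; their norms are written $|\cdot|$. Define $A\colon H\to H_\nu$ and $M\colon H\to H$ by
$$Af(s)=\int_{-h}^s\frac fU\,dt,\qquad Mf(s)=U(s)\int_{-h}^s\frac fU\,dt .$$
These operators are compact, and
$$A^*\zeta=\frac1{\rho_0U}\int_{(s,0]}\zeta\,d\nu,\qquad M^*f=\frac1{\rho_0U}\int_s^0\rho_0Uf\,dt .$$
Integrating the derivative of $|\int_{-h}^sf/U|^2$, we obtain
\begin{equation}\label{AM}
|Af|^2\le C\,|Mf|\,|f| .
\end{equation}

Put $K=A^*A$. If $Kf=f\ne0$, then by \eqref{nu} the function $\zeta=\int_{-h}^sf/U$ solves \eqref{crit} together with the conditions stated after it. As the current is non-critical, $1$ is not in the spectrum of $K$. Let $P$ be the spectral projection of $K$ for the interval $(1,\infty)$. Then
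\begin{equation}\label{gap}
\|(1-P)A^*\|<1,\qquad K\ge1+\delta\ \hbox{ on the range of }P,
\end{equation}
for some $\delta>0$.\medskip

{\bf The reduced system}\smallskip

Let $m=(\det DF)(DF)^{-1}u$. This field is divergence-free in $(x,y,s)$, and $m_3$ vanishes on the levels $s=z_j$ and in the non-uniform layers. Fix a large $r_1$, so that Proposition \ref{p2}$(i)$ holds for $r\ge r_1$. Multiply $\zeta$ by a smooth cutoff which is $0$ for $r\le r_1$ and $1$ for $r\ge2r_1$, and keep the name $\zeta$. Define
$$v_1=m_1-U(1+\zeta_s),\qquad v_2=m_2,\qquad v_3=m_3+U\zeta_x .$$
For $r\ge2r_1$ we have $m_\parallel=(1+\zeta_s)u_\parallel$ and $m_3=u_3-u_1\zeta_x-u_2\zeta_y$, whence
\begin{equation}\label{vw}
v_\parallel=(1+\zeta_s)w_\parallel,\qquad v_3=w_3-w_1\zeta_x-w_2\zeta_y .
\end{equation}
So $v$ and $w$ are comparable there if $r_1$ is large enough.

We regard $W=(v_1,v_2,v_3,\zeta)$ as a function on $\R^2$ with values in $H^3\times H_\nu$. By \eqref{sz}, \eqref{vw} and the description of $\nu$,
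\begin{equation}\label{size}
|W|\le C\jb r^{-\gamma},\qquad\int_{r<R}|W|^2\le C+CE(R)=o(R).
\end{equation}
Set
$$Q(W)=|v_2|^2+|v_3|^2+|\zeta|^2-|v_1|^2,\qquad\N=\jb r^{-\gamma}|W|+{\bf 1}_{\{r\le3r_1\}} .$$
The letter $N$ denotes any $H$-valued function on $\R^2$, or pair of such functions, with $|N|\le C\N$. It may change from one occurrence to the next.

\begin{lemma}\label{sys}
With $d=\pa_xv_1+\pa_yv_2$ we have, in the sense of distributions on $\R^2$,
\begin{gather}
\pa_yv_1-\pa_xv_2=\dv N,\label{S1}\\
\pa_x\zeta+Ad=0,\qquad v_3+Md=0,\label{S2}\\
v_1+A^*\zeta+M^*(\pa_xv_3+\dv N)=N.\label{S3}
\end{gather}
Moreover,
\begin{equation}\label{TQ}
|2T_{11}+Q(W)|\le C\N(|W|+\N),\qquad|T_{11}|+|T_{12}|\le C(|W|^2+\N^2).
\end{equation}
\end{lemma}

{\em Proof.} By Proposition \ref{p2}$(iii)$, $\nabla_{x,y}\phi$ is bounded and equals $w_\parallel+w_3\nabla_{x,y}\zeta$ for $r\ge2r_1$. Thus
\begin{equation}\label{gphi}
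\nabla_{x,y}\phi=v_\parallel+N,
\end{equation}
which implies \eqref{S1}.

The equation $\dv m=0$ reads $d=-\pa_sm_3-U\pa_x\zeta_s$. Divide it by $U$, which is constant in each layer where $m_3\not\equiv0$, and integrate from $-h$ to $s$. Since $\zeta$ is continuous in $s$ and vanishes at $-h$, we get $\int_{-h}^sd/U=-m_3/U-\zeta_x$ for every $s$. This is \eqref{S2}, because $m_3=0$ on the support of $\nu$.

Let now $r>2r_1$. The equation $B=B_0(s)$ becomes
\begin{equation}\label{ber}
p=p_0(s)-g\rho_0\zeta-\rho_0\big(Uw_1+\tfrac12\,w\cdot w\big).
\end{equation}
On the other hand, we may integrate the vertical momentum equation in $z$ from $s+\zeta$ to $\eta_n$. By the boundary conditions this gives
$$p=p_0(s)+g\int_s^0\rho_0\zeta_s\,dt+\dv\int_s^0\rho_0w_3m_\parallel\,dt-\rho_0w_3m_3 .$$
Subtract the two expressions, divide by $\rho_0U$ and use \eqref{nu}. The result is
$$w_1+A^*\zeta+M^*\dv(w_3m_\parallel/U)=\big(w_3m_3-\tfrac12\,w\cdot w\big)/U .$$
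Here $w_1=v_1+N$ and $w_3m_\parallel/U=(v_3,0)+N$, and the right-hand side is of type $N$. This is \eqref{S3} for $r>2r_1$. To get it on $\R^2$, multiply by a smooth function supported in $r>2r_1$ and equal to $1$ for $r\ge3r_1$. All the terms which are added or omitted have the form $N+M^*\dv N$ with $N$ bounded and supported in $r\le3r_1$.

Finally, insert \eqref{ber} into the definition of $T_{11}$. We have $dz=(1+\zeta_s)\,ds$ and $\int p_0\zeta_s\,ds=g\int\rho_0\zeta\,ds$. The linear terms therefore cancel, and \eqref{nu} gives
$$2T_{11}=\int_{-h}^0\rho_0\,(w_1^2-w_2^2-w_3^2)(1+\zeta_s)\,ds-\int\zeta^2d\nu\qquad(r\ge2r_1).$$
Together with \eqref{vw} and $T_{12}=\int\rho w_1w_2\,dz$, this proves \eqref{TQ}. \hfill$\square$\medskip

The form $Q$ is indefinite. However, it is positive on approximate solutions of the linear system, apart from the longest waves in the range of $P$.

\begin{lemma}\label{alg}
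There are $c,C,\kappa_0>0$, and for each $\kappa\in(0,\kappa_0)$ a constant $C_\kappa$, with the following property. Let $\xi\in\R^2$, $\tau\ge0$, $W\in H^3\times H_\nu$ and $d,f\in H$ satisfy
\begin{gather}
|\xi_2v_1-\xi_1v_2|+|f|\le\jb\xi\tau,\label{a1}\\
|d-i\xi_1v_1-i\xi_2v_2|+|i\xi_1\zeta+Ad|\le\tau,\qquad v_3+Md=0,\label{a2}\\
|v_1+A^*\zeta+M^*(i\xi_1v_3+f)|\le\tau.\label{a3}
\end{gather}
Then
$$Q(W)\ge c|W|^2-C_\kappa\tau^2-C\,{\bf 1}_{\{|\xi|\le\kappa\}}|Pv_1|^2 .$$
\end{lemma}

{\em Proof.} We use twice the following elementary fact: for fixed $\theta<1$,
\begin{equation}\label{el}
|v_1|\le\theta\,|(v_2,v_3,\zeta)|+e\quad\hbox{implies}\quad Q(W)\ge c|W|^2-Ce^2 .
\end{equation}

{\em Case 1: $|\xi|\le\kappa_0\le1$.} By \eqref{a3} and \eqref{gap}, the hypothesis of \eqref{el} holds with $e=|Pv_1|+C(|\xi||W|+\tau)$. For small $\kappa_0$ this settles the range $|\xi|\le\kappa$. Further, \eqref{a1} and \eqref{a2} give $i\xi_1d=-|\xi|^2v_1+O(\tau)$, and so $\xi_1^2\zeta=-|\xi|^2Av_1+O(\tau)$. Multiplying \eqref{a3} by $\xi_1^2$, we get
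$$(|\xi|^2K-\xi_1^2)v_1=O(|\xi|^3|W|+\tau).$$
For $|\xi|\ge\kappa$ it follows from \eqref{gap} that $|Pv_1|\le C\kappa_0|W|+C\kappa^{-2}\tau$. Thus \eqref{el} also settles the range $\kappa\le|\xi|\le\kappa_0$, provided $\kappa_0$ is small. We fix such a $\kappa_0$; it does not depend on $\kappa$.

{\em Case 2: $|\xi|\ge\kappa_0$ and $|\xi_2|\ge2|\xi_1|$.} Here \eqref{a1} gives $|v_1|\le\frac12|v_2|+C\tau$, and \eqref{el} applies.

{\em Case 3: $|\xi|\ge\kappa_0$ and $|\xi_2|\le2|\xi_1|$.} Now $\jb\xi\le C|\xi_1|$. Put $t=\xi_2/\xi_1$ and $a=d/(i\xi_1)$. Then
$$v_2=tv_1+O(\tau),\quad a=v_1+tv_2+O(\tau),\quad Aa=-\zeta+O(\tau),\quad Ma=-\frac{v_3}{i\xi_1}.$$
Write $\varepsilon=\tau|W|+\tau^2$. Taking the scalar product of the vector in \eqref{a3} with $a$, we find
$$|v_1|^2+|v_2|^2+|v_3|^2=|\zeta|^2+O(\varepsilon).$$
Consequently $Q(W)=2|v_2|^2+2|v_3|^2+O(\varepsilon)$. By \eqref{AM} we also have
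$$|W|^2=2|\zeta|^2+O(\varepsilon)\le C|Ma||a|+C\varepsilon\le C|v_3||W|+C\varepsilon .$$
Hence $|W|^2\le C(|v_3|^2+\tau^2)$, and $Q(W)\ge c|W|^2-C\tau^2$. \hfill$\square$\medskip

The remaining long waves satisfy an elliptic equation.

\begin{lemma}\label{ell}
We have $Pv_1=G+\dv(J*v_1)$, where $J$ is a pair of operator-valued kernels with $\int\jb r^4\|J\|<\infty$, and
$$\int\jb x^q|G|^2\le C_q\int\jb x^q\N^2\qquad\hbox{for }|q|<1 .$$
\end{lemma}

{\em Proof.} Apply $\pa_x^2$ to \eqref{S3} and eliminate $\zeta$ and $v_3$ by \eqref{S2}. Then substitute $\pa_xd=\Delta v_1-\pa_y\dv N$, which follows from \eqref{S1}. With $K(\xi)=K-\xi_1^2M^*M$, the Fourier transform of the resulting equation is
\begin{equation}\label{sym}
\big(|\xi|^2K(\xi)-\xi_1^2\big)\hat v_1=\sum_l b_l(\xi)\hat N_l .
\end{equation}
The sum is finite, each $N_l$ is of type $N$, and each $b_l$ is an operator-valued polynomial without constant or linear terms.

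For small $\xi$ the spectrum of $K(\xi)$ avoids a fixed neighborhood of $1$. So its spectral projection $P(\xi)$ for $(1,\infty)$ is smooth there. Let $\chi\in C_0^\infty(\R^2)$ be supported in this region and equal to $1$ near $0$. Consider the symbols
$$\chi(\xi)\,\big(K(\xi)-\xi_1^2/|\xi|^2\big)^{-1}P(\xi)\,|\xi|^{-2}b_l(\xi),$$
the inverse being taken on the range of $P(\xi)$. They are smooth compactly supported functions of $(\xi,\xi/|\xi|)$, so the multiplier theorem applies to them. Let $G$ be the sum of these multipliers applied to the $N_l$. It satisfies the required estimate.

Since $\gamma>1/4$, the functions $v_1$, $N_l$ and $G$ lie in $L^9$. By \eqref{sym} the Fourier transform of $(\chi P)(D)v_1-G$ is supported at the origin. This function is thus a polynomial in $L^9$, hence zero. Finally, the symbol $P-\chi(\xi)P(\xi)$ is smooth and vanishes at $0$. We can write it as $i\xi\cdot\hat J(\xi)$, with $\hat J$ smooth and equal to $-i\xi|\xi|^{-2}P$ for large $\xi$. Then $J$ is $O(1/r)$ at the origin and decreases rapidly at infinity. \hfill$\square$

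\section{Slowly Decaying Waves}

The flux through a single plane $x={\rm const}$ may now be undefined. But its averages over such planes still vanish in the limit, and this is enough to improve the decay.

\begin{proposition}\label{wt}
For every $q<1$ we have $\int_{\R^2}\jb x^q|W|^2<\infty$.
\end{proposition}

{\em Proof.} We first show that, for $|q|<1$,
\begin{equation}\label{boot}
\int\jb x^q\N^2<\infty\quad\hbox{implies}\quad\int\jb x^q|W|^2<\infty .
\end{equation}
For $1\le\ell\le R\le L$ put
$$\mu(x)=\jb{x/\ell}^q\jb{x/R}^{-3},\qquad\sigma^2=\mu(x)\,\jb{r/L}^{-4},\qquad\sigma>0 .$$
Then $\sigma\in L^2(\R^2)$. With constants independent of $\ell,R,L$, we have
\begin{equation}\label{mod}
|\nabla\sigma|\le C\sigma/\ell,\qquad\sigma(X)\le C\jb{X-X'}^4\sigma(X')\quad(X,X'\in\R^2).
\end{equation}

Test \eqref{divT} for $i=1$ with $\jb{r/L}^{-4}\int_0^x\mu$. Since $\mu$ is integrable, \eqref{TQ} and \eqref{size} give
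\begin{equation}\label{flux}
\Big|\int\sigma^2T_{11}\Big|\le\frac{C_{\ell,R}}L\int\jb{r/L}^{-5}(|W|^2+\N^2)\longrightarrow0\qquad\hbox{as }L\to\infty .
\end{equation}

Below $\|\cdot\|$ is the norm of $L^2(\R^2)$. Multiply \eqref{S1}--\eqref{S3} by $\sigma$ and commute $\sigma$ with the derivatives. Take as $W$, $d$, $f$ in Lemma \ref{alg} the Fourier transforms of $\sigma W$, $\sigma d$ and $\sigma\dv N-\sigma_xv_3$, where $N$ is the pair on the left of \eqref{S3}. They satisfy \eqref{a1}--\eqref{a3} for almost every $\xi$, with a function $\tau(\xi)$ such that
$$\|\tau\|\le C\|\sigma\N\|+C\ell^{-1}\|\sigma W\| .$$
By Lemma \ref{ell},
$$\sigma Pv_1=\sigma G+\dv\big(\sigma\,(J*v_1)\big)-\nabla\sigma\cdot(J*v_1),$$
and $\|\sigma\,(J*v_1)\|\le C\|\sigma W\|$ by \eqref{mod}. Hence
$$\|P\,\widehat{\sigma v_1}\|_{L^2(|\xi|\le\kappa)}\le C\|\sigma G\|+C(\kappa+\ell^{-1})\|\sigma W\| .$$
Integrate the inequality of Lemma \ref{alg} in $\xi$. Choosing first $\kappa$ small and then $\ell$ large, we obtain from Plancherel's theorem
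$$\int\sigma^2Q(W)\ge c\|\sigma W\|^2-C\|\sigma\N\|^2-C\|\sigma G\|^2 .$$
From now on $\ell$ is fixed, so that $\sigma^2\le C\jb x^q$. By \eqref{TQ}, Young's inequality and Lemma \ref{ell},
$$\|\sigma W\|^2\le C\Big|\int\sigma^2T_{11}\Big|+C\int\jb x^q\N^2,$$
where $C$ does not depend on $R$ or $L$. Let $L\to\infty$, using \eqref{flux}, and then $R\to\infty$. Monotone convergence gives \eqref{boot}.

Now $\N^2\le C\jb r^{-4\gamma}$ and $4\gamma>1$. So the hypothesis of \eqref{boot} holds for $q<4\gamma-2$, and in particular for some $q\in(-1,0)$. Also $\N^2\le\jb x^{-1/2}|W|^2$ for large $r$. Hence the conclusion of \eqref{boot} for $q$ implies its hypothesis for all exponents up to $q+\frac12$. Finitely many steps reach any $q<1$. \hfill$\square$\medskip

{\em Proof of Theorem \ref{th2}.} By Proposition \ref{wt}, $W\in L^2$. Hence $\Theta$, $T_{11}$ and $T_{12}$ are integrable. Testing \eqref{divT} with $x\alpha(x/R)\alpha(y/R)$ shows that $\int T_{11}=0$. By \eqref{gphi} and Lemma \ref{log}, the norm of $\phi(x,y,\cdot)$ in $H$ is at most $C\log(2+r)$.

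Let $L=R^{1/4}$ and $\psi=y\,\alpha(x/R)\,\alpha(y/L)$. Multiply \eqref{main} by $\psi_y$ and use \eqref{divT} for $i=2$:
\begin{equation}\label{fin}
\int\psi_y(\Theta+T_{11})=-\int\psi_xT_{21}-\int\psi_{xy}Y_1-\int\psi_{yy}Y_2 .
\end{equation}
The functions $\psi_y$ are uniformly bounded and tend to $1$ as $R\to\infty$. So the left-hand side tends to $\int\Theta$. For large $R$ the three integrands on the right are supported in the part of the rectangle $|x|\le2R$, $|y|\le2L$ where $r>3r_1$. We estimate them in turn.

First, $|\psi_x|\le CL/R$ and $|T_{21}|\le C|W|$. By the Cauchy--Schwarz inequality the first term is $O\big((L/R)\sqrt{RL}\big)=O(R^{-1/8})$.

Secondly, $Y_1=\int\rho_0\phi\,m_1\,ds$, and $m_1=U+O(R^{-\gamma})$ on the support of $\psi_{xy}$. In the part containing $U$ we integrate by parts in $y$. Since $|\phi_y|\le C|W|$, this part is again $O(R^{-1/8})$. As $|\psi_{xy}|\le C/R$, the remainder is $O(LR^{-\gamma}\log R)$, which tends to zero because $\gamma>1/4$.

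Thirdly, $|\psi_{yy}|\le C/L$ and $|Y_2|\le C|W|\log R$. By Proposition \ref{wt} with $q=7/8$, the integral of $|W|$ over the rectangle is at most $C(LR^{1/8})^{1/2}$. So the last term is $O(R^{-1/16}\log R)$.

Thus $\int\Theta=0$, and Lemma \ref{end} completes the proof. \hfill$\square$\medskip

{\em Proof of Corollary \ref{cor}.} Since $\curl u=0$, the function $B$ is constant, and the surface condition at infinity gives $p=\frac12\rho(U^2-|u|^2)-g\rho z$. Hence the wave decays with exponent $1/2$ and $E(R)=o(R)$. In the proof of Theorem \ref{th2}, condition \eqref{T} was used in two places. In Proposition \ref{p2} it served to show that $\rho$ and $B$ are constant and $\curl u=0$, which we already know. Therefore $\Theta=0$. In place of Lemma \ref{end} we note that the field $u=u_1e_1$ is free of curl and divergence, so it equals $Ue_1$. Then $\pa_x\eta_1=0$, and $\eta_1=0$. \hfill$\square$

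\section{Linear Waves and Remaining Cases}

Let us comment on the hypotheses. For one uniform layer, the linearized problem has a plane wave with wave vector $\xi\ne0$ whenever
$$U^2\xi_1^2=g|\xi|\tanh(h|\xi|).$$
For every $U>0$ this curve is asymptotically parabolic, so it contains an arc with non-vanishing curvature. Superpose the corresponding plane waves with a smooth density supported in this arc. By stationary phase we get a nonzero solution of the linearized problem which is $O(r^{-1/2})$ with all its derivatives. In this sense the rate in Corollary \ref{cor} is optimal. We make no claim about the existence of nonlinear waves with exactly this decay.

Some hypothesis excluding stagnant or recirculating fluid is necessary. Indeed, the compactly supported Euler flow of Gavrilov [G] can be placed under the flat surface of water at rest.

For critical currents, and for currents which are not regular, we have proved nonexistence only for $\gamma>1$. One may ask whether $o(r^{-1/2})$ is enough there too. We have not treated infinite depth, or currents whose direction in the frame of the wave changes with height. In the latter case $w_2\ne u_2$, and the right-hand side of \eqref{main} is no longer an integral of squares.

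\bigskip\bigskip
\centerline{REFERENCES}

\bigskip\noindent [AH] S. Agmon, L. H\"ormander, {\it Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976), 1--38.

\medskip\noindent [AIT] T. Alazard, M. Ifrim, D. Tataru, {\it A Morawetz inequality for water waves}, Amer. J. Math. 144 (2022), 607--699.

\medskip\noindent [BS] A. de Bouard, J.-C. Saut, {\it Solitary waves of generalized Kadomtsev--Petviashvili equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14 (1997), 211--236.

\medskip\noindent [C] W. Craig, {\it Non-existence of solitary water waves in three dimensions}, Phil. Trans. R. Soc. Lond. A 360 (2002), 2127--2135.

\medskip\noindent [CFWW] R.M. Chen, L. Fan, S. Walsh, M.H. Wheeler, {\it Rigidity of three-dimensional internal waves with constant vorticity}, J. Math. Fluid Mech. 25 (2023).

\medskip\noindent [CWW] R.M. Chen, S. Walsh, M.H. Wheeler, {\it Existence and qualitative theory for stratified solitary water waves}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 517--576.

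\medskip\noindent [G] A.V. Gavrilov, {\it A steady Euler flow with compact support}, Geom. Funct. Anal. 29 (2019), 190--197.

\medskip\noindent [GS] M.D. Groves, S.-M. Sun, {\it Fully localised solitary-wave solutions of the three-dimensional gravity-capillary water-wave problem}, Arch. Ration. Mech. Anal. 188 (2008), 1--91.

\medskip\noindent [H] V.M. Hur, {\it Exact solitary water waves with vorticity}, Arch. Ration. Mech. Anal. 188 (2008), 213--244.

\medskip\noindent [HN] F. Hamel, N. Nadirashvili, {\it Shear flows of an ideal fluid and elliptic equations in unbounded domains}, Comm. Pure Appl. Math. 70 (2017), 590--608.

\medskip\noindent [LN] E. Lokharu, D. Nilsson, {\it Nonexistence of fully localized three-dimensional solitary gravity waves}, arXiv:2612.05401.

\medskip\noindent [NV] N. Nadirashvili, S. Vl\u adu\c t, {\it Integral geometry of Euler equations}, arXiv:1608.08850.

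\medskip\noindent [RRT] J.L. Rubio de Francia, F.J. Ruiz, J.L. Torrea, {\it Calder\'on--Zygmund theory for operator-valued kernels}, Adv. in Math. 62 (1986), 7--48.

\medskip\noindent [W] E. Wahl\'en, {\it Non-existence of three-dimensional travelling water waves with constant non-zero vorticity}, J. Fluid Mech. 746 (2014), R2.

\end{document}
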